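\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\rev}{\mathrm{rev}}

\title[Speed and positive harmonic functions]{Speed and Positive Harmonic
Functions on Unimodular Random Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Angel, Hutchcroft, Nachmias and Ray proved that an infinite unimodular random
planar map of finite expected degree is either parabolic or hyperbolic, and that
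its type governs a long list of properties. We extend this dichotomy with no
additional hypothesis: the map is hyperbolic if and only if the random walk has
positive speed, if and only if the map admits a non-constant positive harmonic
function. This answers a question and proves a conjecture of those authors. We
also give a negative answer to their question on the complement of the trace of
the walk.
\end{abstract}

\maketitle

\section{Introduction}

The Euclidean and hyperbolic planes can be told apart by following a Brownian
particle, or by listing their positive harmonic functions:
\begin{quote}
\textbf{In the Euclidean plane,} Brownian motion travels a distance of order
$\sqrt t$ in time $t$, and all positive harmonic functions are constant,
\end{quote}
whereas
\begin{quote}
\textbf{in the hyperbolic plane,} Brownian motion escapes at a linear rate, and
each ideal boundary point carries a positive harmonic function of its own.
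\end{quote}

A parallel division of bounded degree planar graphs into two types goes back to
He and Schramm \cite{HS} and Benjamini and Schramm \cite{BS96}. Angel,
Hutchcroft, Nachmias and Ray \cite{AHNR} showed that the degree bound can be
traded for statistical homogeneity. Their Dichotomy Theorem concerns infinite,
ergodic, unimodular random planar maps of finite expected degree, and asserts the
equivalence of seventeen conditions. These include vanishing average curvature,
invariant amenability, and the absence of non-constant \emph{bounded} harmonic
functions. The map is \textbf{parabolic} if the conditions hold and
\textbf{hyperbolic} if they fail. Tim\'ar \cite{Timar} recently found a further
characterization of the type, through percolation in half-planes.

The two classical criteria above are missing from the list, and were left as open
problems in \cite[\S9]{AHNR}. The purpose of this paper is to establish both.

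\begin{thm*}
On a parabolic map the random walk is at most diffusive and every positive
harmonic function is constant. On a hyperbolic map the walk is ballistic and
non-constant positive harmonic functions exist.
\end{thm*}

\subsection{The Extended Dichotomy Theorem}

We write $d$ for the graph distance and $X$ for simple random walk started at the
root $\rho$. The remaining definitions are recalled in
Section~\ref{sec:background}.

\begin{mainthm}[The Extended Dichotomy Theorem]\label{thm:main}
Let $(M,\rho)$ be an infinite, ergodic, unimodular random rooted planar map with
$\E[\deg(\rho)]<\infty$. The following are equivalent:
\begin{enumerate}[nosep]
\item\label{iPar} $(M,\rho)$ is parabolic, that is, it satisfies the seventeen
conditions of \cite[Theorem~1]{AHNR}.
\item\label{iPos} Almost surely, every positive harmonic function on $M$ is
constant.
\item\label{iSpeed} Almost surely, $d(\rho,X_n)/n\to0$.
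\item\label{iDiff} $\E[\deg(\rho)\,d(\rho,X_n)^2]=O(n)$.
\end{enumerate}
If these conditions fail, then $d(\rho,X_n)/n$ converges almost surely to a
positive constant.
\end{mainthm}

Three implications are known or immediate. That \eqref{iPos} implies \eqref{iPar}
is contained in the Dichotomy Theorem. That \eqref{iPar} implies \eqref{iDiff} is
deduced in \cite[Theorem~9.1]{AHNR} from the work of Ding, Lee and Peres
\cite{DLP}, and \eqref{iDiff} implies \eqref{iSpeed} by Kingman's theorem. We
prove that \eqref{iSpeed} implies \eqref{iPar}, which answers
\cite[Question~9.2]{AHNR}, and that \eqref{iPar} implies \eqref{iPos}, which is
\cite[Conjecture~9.3]{AHNR}. The moment hypothesis cannot be dropped: the
thickened double canopy tree of \cite[\S5.2]{AHNR} is a limit of finite planar
maps for which \eqref{iPos} and \eqref{iSpeed} both fail.

Positive speed was previously known for hyperbolic maps of at most exponential
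growth, by results of Benjamini, Lyons and Schramm \cite{BLS} or of Benjamini and
Curien \cite{BC}. Those results do not use planarity, and for general graphs
their growth assumption cannot be removed; see \cite[\S9.1]{AHNR}. Positive speed
was also known for trees (see \cite{CLP}), for particular models
\cite{Curien,BPP,Paquette}, and, under a second moment assumption, in the
hyperbolic metric of the circle packing of a triangulation \cite{AHNR16}.

As far as we know, \eqref{iPos} had been obtained only as a consequence of
recurrence. Parabolic maps are recurrent when the degrees are bounded \cite{BS01}
or have an exponential tail \cite{GN}, but can be transient in general. Moreover,
\eqref{iPos} is not a formal consequence of its analogue for bounded functions.
The lamplighter group over $\Z$ has no non-constant bounded harmonic functions,
but it has non-constant positive ones \cite{AK}.

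For the speed, we construct an invariant measure on \emph{walls} made of vertices
of bounded degree, and show that the walk leaves walls behind at a positive rate.
For positive harmonic functions we argue by contradiction, in two steps. In
Section~\ref{sec:degrees} we show that a non-constant positive harmonic function
on a parabolic map forces the degrees to grow subexponentially with the distance
from the root. In Section~\ref{sec:positive} we use this to show that harmonic
measure on the trace of a two-sided walk is tight along some sequence of starting
points tending to infinity, which is incompatible with the mass transport
principle. The sign change arguments in both steps are in the tradition of total
positivity for planar networks \cite{CIM,Fomin}.

\subsection{The trace need not enclose the root}

It was observed in \cite{AHNR} that the conjecture on positive harmonic functions
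would follow if, on every parabolic map, the complement of the trace of the walk
had only finite components. Whether this is so is \cite[Question~9.4]{AHNR}. It
turns out that this route is closed.

\begin{mainthm}\label{thm:trace}
There is a parabolic unimodular random planar map, of finite expected degree and
with finite faces, on which the complement of the trace of simple random walk has
an infinite component almost surely.
\end{mainthm}

\section{Unimodular Maps}\label{sec:background}

\subsection{Unimodularity and the type}

We follow the terminology of \cite[\S2]{AHNR}. Graphs are connected and locally
finite, and may have loops and multiple edges. We write $G=(V,E)$ for the
underlying graph of $M$, $B(x,r)$ for the set of vertices within distance $r$ of
$x$, and $\partial A$ for the set of vertices outside $A$ with a neighbour in
$A$. Sums over neighbours count multiplicity. A \textbf{ray} is an infinite simple
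path.

A random rooted map, possibly carrying marks, is \textbf{unimodular} if it
satisfies the mass transport principle
\[
\E\sum_{v}f(M,\rho,v)=\E\sum_v f(M,v,\rho)
\]
for every non-negative measurable function $f$ of doubly rooted maps. It is
\textbf{ergodic} if events that do not depend on the root have probability $0$ or
$1$. Events that assert the existence of a function with some Borel property are
analytic, and we complete our measures so that they are measurable.

From now on $X=(X_n)_{n\in\Z}$ consists of two independent simple random walks
from $\rho$. Let $\P_\rev$ be the law obtained by biasing by $\deg(\rho)$; it has
the same null sets as $\P$. Under $\P_\rev$ the pair $(M,X)$ is stationary under
time shifts, and it is ergodic when $(M,\rho)$ is \cite[\S4]{AL}. By Kingman's
theorem $d(X_0,X_n)/n$ then converges, almost surely and in mean, to a constant
$s$ called the \textbf{speed}.

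A graph is \textbf{Liouville} if its bounded harmonic functions are constant. It
has the \textbf{intersection property} if the traces of two independent walks,
from any two vertices, have infinite intersection almost surely. A unimodular
graph is \textbf{hyperfinite} if it is the increasing union of unimodular
percolations with finite clusters. We use the following results from \cite{AHNR},
several of which originate in \cite{AL,BLS,BCG}.

\begin{thm}[{\cite[Theorems 1, 3.4, 3.17, Proposition 3.7, Lemmas 3.8,
7.7]{AHNR}}]\label{thm:known}
Let $(M,\rho)$ be as in Theorem~\ref{thm:main}. The following hold almost surely.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item If $M$ is parabolic, then it is hyperfinite, is Liouville, and has the
intersection property.
\item $G$ has one, two or infinitely many ends. If it has one, then $M$ is
properly embedded in the plane. If it has two, then $M$ is parabolic and
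recurrent. If it has infinitely many, then $M$ is hyperbolic and every infinite
component of the complement of a finite set is transient.
\item If $M$ is hyperbolic, then there are a constant $D$ and a non-empty
unimodular percolation $\omega$ such that $\omega$ is a forest, each component of
$\omega$ is infinite with positive Cheeger constant, and each vertex of $\omega$
has degree at most $D$ in $G$.
\end{enumerate}
\end{thm}

\subsection{Potential theory}

We refer to \cite{LP} for background. We write $\P_x$ and $\E_x$ for the law and
expectation of a walk $Z$ from $x$ on a fixed graph, $P$ for its transition
operator, and $\cE(f)$ for the Dirichlet energy of $f$. If $f\ge0$ is harmonic at
$x$, then
\begin{equation}\label{eq:harnack}
f(y)\le\deg(x)f(x)\qquad\text{for every }y\sim x.
\end{equation}
For $U\subseteq V$, let $g_U(x,y)$ be the expected number of visits to $y$ by the
walk from $x$ before it leaves $U$, divided by $\deg(y)$. Put $g=g_V$. These
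functions are symmetric and satisfy $g_U(x,y)\le g_U(y,y)$.

\begin{lem}\label{lem:connected}
Let $G$ be transient, let $y\in U\subseteq V$, and let $w:V\to[0,\infty)$ be
superharmonic on $U$. Then $\{x: g_U(y,x)>w(x)\}$ is empty or connected.
\end{lem}

\begin{proof}
If $U$ is finite, then $g_U(y,\cdot)-w$ is subharmonic on $U\setminus\{y\}$ and
non-positive off $U$. By the maximum principle, each component of the set where
it is positive contains $y$. For general $U$, take an increasing union over
finite subsets.
\end{proof}

\begin{lem}\label{lem:flat}
Let $(G,\rho)$ be unimodular and transient. Almost surely,
$g(y,x)-g(y,x')\to0$ as $y\to\infty$, for all $x,x'\in V$.
\end{lem}

\begin{proof}
Let $t\geq1$ be an integer. If $A$ is finite and $f=g_A(y,\cdot)$, then
$\cE(f\wedge t)\le\cE(f,f\wedge t)=f(y)\wedge t$. Hence
$\cE(g(y,\cdot)\wedge t)\le t$ by Fatou's lemma. Let $y$ send to $x$ the mass
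\[
\sum_{x'\sim x}\big(g(y,x)\wedge t-g(y,x')\wedge t\big)^2 .
\]
Each vertex sends at most $2t$, so almost surely each vertex receives finite mass.
Given $x\sim x'$, the truncation has no effect once $t$ exceeds $g(x,x)$ and
$g(x',x')$. This proves the claim for neighbours, and hence for all pairs.
\end{proof}

A positive harmonic function $h$ is \textbf{minimal} if every harmonic function
between $0$ and $h$ is a multiple of $h$.

\begin{lem}\label{lem:minimal}
If $G$ is Liouville and admits a non-constant positive harmonic function, then it
admits an unbounded minimal one $h$, and $h(X_n)\to0$ almost surely as
$n\to\pm\infty$.
\end{lem}

\begin{proof}
The positive harmonic functions with $h(\rho)=1$ form a compact convex set by
\eqref{eq:harnack}, and its extreme points are minimal. By the Krein--Milman
theorem some minimal $h$ is non-constant, and therefore unbounded. The decreasing
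limit of $P^n(h\wedge1)$ is a bounded harmonic function below $h$, so it vanishes
by minimality. Thus the almost sure limit of the martingale $h(X_n)$ is zero, and
likewise for $h(X_{-n})$.
\end{proof}

\section{Speed}\label{sec:speed}

\begin{thm}[Theorem~\ref{thm:main}, \eqref{iSpeed} implies \eqref{iPar}]
\label{thm:speed}
Let $(M,\rho)$ be as in Theorem~\ref{thm:main}. If $M$ is hyperbolic, then $s>0$.
\end{thm}

\subsection{Walls}

We say that a set $W\subseteq V$ \textbf{splits} $X$ if $X$ visits $W$ only
finitely often, and $X_{-n}$ and $X_n$ lie in different components of
$G\setminus W$ for all large $n$. A \textbf{wall measure} is a measure $\mu$ on
subsets of $V$, determined by $G$ and possibly by a unimodular percolation on $G$
without reference to the root, such that $\mu\{W:v\in W\}\le K$ for some constant
$K$ and all $v$.

\begin{lem}\label{lem:walls}
If $\mu$ is a wall measure and $\mu\{W:W\text{ splits }X\}>0$ with positive
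probability, then $s>0$.
\end{lem}

\begin{proof}
Let $N_t$ be the $\mu$-measure of the sets that split $X$, are first visited at
time $t$, and are last visited no later than time $t+L$. The sequence $(N_t)$ is
stationary under $\P_\rev$, and $\E_\rev N_0>0$ if the constant $L$ is large
enough. A set counted by $N_t$ with $0<t<n-L$ meets every path from $X_0$ to
$X_n$. Considering a geodesic, we obtain
\[
\sum_{0<t<n-L}N_t\le K\big(d(X_0,X_n)+1\big).
\]
Taking expectations and letting $n\to\infty$ gives $Ks\ge\E_\rev N_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:speed}}

By Theorem~\ref{thm:known}(b), $G$ has one end or infinitely many.

\medskip\noindent\textbf{Case 1: infinitely many ends.}
Choose $r$ and $D$ so that, with positive probability, all degrees in $B(\rho,r)$
are at most $D$ and $G\setminus B(\rho,r)$ has at least two infinite components.
These components are transient, so the walk has a positive probability of
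eventually staying in any given one of them. Thus $B(\rho,r)$ splits $X$ with
positive probability. Let $\mu$ be the sum of unit masses at $B(v,r)$, over all
$v$ for which this ball contains only degrees at most $D$. This is a wall measure
with $K=(r+1)D^r$, and Lemma~\ref{lem:walls} applies.

\medskip\noindent\textbf{Case 2: one end.}
Let $\omega$ and $D$ be as in Theorem~\ref{thm:known}(c). The components of
$\omega$ are transient. Let $\nu$ be the intensity measure of random
interlacements on $\omega$ \cite{Teixeira}. This is the measure on bi-infinite
paths in $\omega$, modulo time shift, whose restriction to the paths that visit
$y$ is $\deg_\omega(y)$ times the law of a two-sided walk $Y$ on $\omega$ from $y$,
restricted to the event that $Y_n\ne y$ for all $n<0$. Let $\mu$ be the image of
$\nu$ under the map taking a path to its range. It is a wall measure with $K=D$.

Condition on $G$ and $\omega$. Fix a component $T$ of $\omega$ and a vertex
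$y\in T$, and let $W$ be the range of a two-sided walk $Y$ on $T$ from $y$,
independent of $X$. Shifting $Y$ to its first visit to $y$ shows that the law of
$W$ is absolutely continuous with respect to $\mu$. It therefore suffices to show
that $W$ splits $X$ with positive probability.

We first claim that
\begin{equation}\label{eq:avoid}
\P(\text{an independent walk on $G$ from $x$ hits }W)\to0
\qquad\text{as }x\to\infty\text{ in }T.
\end{equation}
Since $T$ has bounded degrees and positive Cheeger constant, there is $C_T<\infty$
such that $\sum_{v\in T}f(v)^2\le C_T\,\cE(f)$ for all finitely supported $f$,
even when the energy counts only the edges of $T$ \cite[Chapter~6]{LP}. For
$x\in T$ and $A$ finite, the choice $f=g_A(x,\cdot)$ gives
$\sum_{v\in T}g_A(x,v)^2\le C_T\,g_A(x,x)$. In particular $g_A(x,x)\le C_T$, and
so
\[
\sum_{v\in T}g(x,v)^2\le C_T^2\qquad\text{for all }x\in T.
\]
By symmetry $g(x,v)\to0$ as $x\to\infty$ in $T$, for each $v\in T$. Hence
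$g(x,\cdot)\to0$ weakly in $\ell^2(T)$. The same bound holds for the Green
function of the graph $T$ itself, so $\theta(v)=\P(v\in W)$ belongs to
$\ell^2(T)$. The probability in \eqref{eq:avoid} is at most
$D\sum_{v\in T}g(x,v)\theta(v)$, which proves the claim.

A tree with positive Cheeger constant has infinitely many ends. We can therefore
choose a finite subtree $T_0$ of $T$ and four infinite components $T_1,\dots,T_4$
of $T\setminus T_0$, numbered in their cyclic order around $T_0$ in the plane.
Each is attached by a single edge, so it has positive Cheeger constant and is
transient. Thus, with some probability $p>0$, the walk $Y$ eventually stays in
$T_1$ in positive time and in $T_3$ in negative time. On this event $W$ contains a
bi-infinite simple path with one tail in $T_1$ and the other in $T_3$. This path
divides the plane into two parts, one containing $T_2$ and the other $T_4$.

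By \eqref{eq:avoid} there are $x\in T_2$ and $x'\in T_4$ from each of which the
walk on $G$ hits $W$ with probability less than $p/4$. With probability at least
$p/2$, independent walks from $x$ and $x'$ then stay in different components of
$G\setminus W$ forever. The two halves of $X$ follow prescribed paths from $\rho$
to $x$ and $x'$ with positive probability, so $W$ splits $X$ with positive
probability. \qed

\section{Separators and the Growth of Degrees}\label{sec:degrees}

In this section and the next we make the following assumption, with the aim of
refuting it.
\begin{quote}
$(\ast)$ $(M,\rho)$ is as in Theorem~\ref{thm:main}, is parabolic, and almost
surely admits a non-constant positive harmonic function.
\end{quote}
Such a map is transient. By Theorem~\ref{thm:known} it is one-ended and properly
embedded in the plane, and Lemma~\ref{lem:minimal} applies to it.

\begin{prop}\label{prop:degrees}
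Under $(\ast)$, almost surely $\log\deg(v)=O\big(\sqrt{d(\rho,v)}\big)$ as
$v\to\infty$.
\end{prop}

We shall find a positive density of \emph{marked} vertices, near which several
positive harmonic functions differ visibly. We then show that a set of small
radius cannot contain many of them. Since vertices of high degree are rare, a
typical marked vertex must be far from all such vertices.

\subsection{Markers}

A \textbf{marker} consists of a finite connected set $Q$, a number $\kappa\ge1$,
vertices $q_{i,a}\in Q$, and positive harmonic functions $h_{i,a}$ on $G$, for
$1\le i\le3$ and $1\le a\le5$, with the following two properties. Write
$x_i=q_{i,1}$. First, $x_i$ is joined to each $q_{i,a}$ by a path in $Q$ along
which the product of the degrees is at most $\kappa$. Second, the function
$f=h_{i,a}$ satisfies
\begin{equation}\label{eq:marker}
f(q_{i,a})>4\sum_{b\ne a}f(q_{i,b})+4\kappa\sum_{j\ne i}f(x_j).
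\end{equation}

\begin{lem}
Under $(\ast)$, a marker exists almost surely.
\end{lem}

\begin{proof}
Call $t\in\Z$ an $L$-time if there is a positive harmonic function $h$ such that
$h(X_t)=1$, $h(X_n)\le1/20$ for $|n-t|\ge L$, and $h(X_n)\to0$ as $|n|\to\infty$.
By Lemma~\ref{lem:minimal} we can fix $L$ so that $0$ is an $L$-time with positive
probability. By ergodicity there are almost surely $L$-times $t_1<\dots<t_5$ with
gaps at least $L$.

Let $\kappa$ be the product of $\deg(X_n)$ over $t_1\le n\le t_5$. Choose $L'$ so
that the five associated functions are at most $1/(80\kappa)$ at $X_n$ whenever
$|n-t_1|\ge L'$. For some deterministic integers $\kappa$ and $L'$, such a
configuration occurs with $t_1=0$ with positive probability. Almost surely it then
occurs at three values of $t_1$ that are at least $L'$ apart. Let $q_{i,a}$ be the
position of the walk at the $a$th time of the $i$th configuration, let $h_{i,a}$
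be the associated function, and let $Q$ be a segment of the trace covering all
these times. The left side of \eqref{eq:marker} equals $1$, and the right side is
at most $16/20+8/80$.
\end{proof}

Call $x$ \textbf{marked} if $B(x,r_0)$ contains a marker and all degrees in this
ball are at most $D$. We fix $r_0\ge1$ and $D\ge2$ so that $\rho$ is marked with
positive probability. In the rest of this section $C$ denotes constants that
depend only on $r_0$, $D$ and $\E[\deg(\rho)]$. A \textbf{marked ball} is a ball
$B(x,r_0)$ with $x$ marked. Each vertex lies in at most $C$ marked balls, and each
marked ball meets at most $C$ others.

\subsection{Counting marked vertices}

Let $S$ be a finite connected set of vertices. A \textbf{cut} for $S$ is a finite
set $\Pi\subseteq V\setminus S$ such that the component of $S$ in $G\setminus\Pi$
is finite. Let $k(S)$ be the least size of a cut.

\begin{prop}\label{prop:count}
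Suppose that each vertex of $S$ is joined to $x_0\in S$ by a path in $S$ along
which the sum of the logarithms of the degrees is at most $\lambda$. Then $S$
contains at most $C(1+\lambda)^3k(S)^{9/5}$ marked vertices.
\end{prop}

What matters is that the exponent $9/5$ is less than $2$. Fix a cut $\Pi$ of size
$k=k(S)$, and let $A$ be the component of $S$ in $G\setminus\Pi$. For each
$v\in\Pi$, minimality gives a ray from $S$ that meets $\Pi$ only at $v$. Hence
$\Pi=\partial A$, and every vertex of $\Pi$ is adjacent to the unique infinite
component of $G\setminus\Pi$. Choose a finite connected subset of this component
that is adjacent to every vertex of $\Pi$, contract it to a point $o$, and keep
one edge from $o$ to each vertex of $\Pi$. The order of these edges around $o$
gives $\Pi$ a cyclic order.

For $v\in\Pi$ and $x\in A\cup\Pi$, let $H_v(x)$ be the probability that the walk
from $x$ first hits $\Pi$ at $v$. The function $H_v$ is positive and harmonic on
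$A$, and
\begin{equation}\label{eq:lastexit}
H_v(x)=\sum_{z\sim v}g_A(x,z)\qquad\text{for }x\in A.
\end{equation}

\begin{lem}\label{lem:arc}
For $x,x'\in A$ and $t>0$, the set $\{v\in\Pi:H_v(x)>tH_v(x')\}$ is a cyclic
interval, possibly empty or equal to $\Pi$.
\end{lem}

\begin{proof}
If not, there are $v_1,v_2,v_3,v_4$ in cyclic order with $v_1,v_3$ in the set and
$v_2,v_4$ outside it. After increasing $t$ slightly, all four inequalities are
strict. Let $F=g_A(x,\cdot)-tg_A(x',\cdot)$. By Lemma~\ref{lem:connected} the
disjoint sets $\{F>0\}$ and $\{F<0\}$ are connected. By \eqref{eq:lastexit} the
first is adjacent to $v_1$ and $v_3$, and the second to $v_2$ and $v_4$. We obtain
two cycles that meet only at $o$ and cross there, which is impossible in the
plane.
\end{proof}

We say that $v_1,v_2,v_3\in\Pi$ are \textbf{separated} on $Q\subseteq A$ if there
are $q_1,q_2,q_3\in Q$ such that $H_{v_a}(q_a)>4H_{v_a}(q_b)$ whenever $a\ne b$.

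\begin{lem}\label{lem:triple}
Let $\cQ$ be a family of disjoint marked balls that are contained in $A$ and
centred in $S$. Any given $v_1,v_2,v_3$ are separated on at most $C(1+\lambda)^3$
members of $\cQ$.
\end{lem}

\begin{proof}
Suppose that they are separated on $Q\in\cQ$. Let $c_a$ be the integer power of
$3/2$ with $1\le H_{v_a}(q_a)/c_a<3/2$. By \eqref{eq:harnack} we have
$|\log(c_a/H_{v_a}(x_0))|\le\lambda+C$, so there are at most $C(1+\lambda)^3$
possible values of $(c_1,c_2,c_3)$. Put
\[
f_a=H_{v_a}/c_a,\qquad \psi_a=f_a-\sum_{b\ne a}f_b .
\]
For $b\neq a$ we have $f_a(q_b)<3/8$. Hence $\psi_a(q_a)>1/4$ and
$\psi_a(q_b)<0$. By \eqref{eq:harnack}, the maximum $m_a$ of $\psi_a$ on $Q$ lies
in $(1/4,C]$.

A walk started where this maximum is attained reaches $q_b$ before leaving $Q$
with probability at least $p=D^{-2r_0}$. Optional stopping gives
$m_a\le(1-p)\max_{\partial Q}\psi_a$, so some neighbour of $Q$ has
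$\psi_a\ge m_a+p/4$. Let $\ell_a$ be the least multiple of $p/8$ that is at least
$m_a$. There are at most $C$ possible values of $(\ell_1,\ell_2,\ell_3)$, and the
set
\[
\Omega_a=\{z\in A\cup\Pi:\psi_a(z)>\ell_a\}
\]
is disjoint from $Q$ and adjacent to it.

The sets $\Omega_1,\Omega_2,\Omega_3$ depend on $Q$ only through the numbers $c_a$
and $\ell_a$. They are disjoint, because $\psi_a+\psi_b\le0$ for $a\ne b$. They
are connected, because every component of $\Omega_a$ meets $\Pi$ by the maximum
principle, and $v_a$ is the only vertex of $\Pi$ at which $\psi_a$ is positive. If
three members of $\cQ$ gave the same six numbers, then together with the sets
$\Omega_a$ they would form a $K_{3,3}$ minor of $G$. So each choice of the numbers
arises from at most two members.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
A marked ball that is centred in $S$ but not contained in $A$ meets $\Pi$, so
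there are at most $Ck$ such balls. Among the others we can select a disjoint
family $\cQ$ containing a proportion at least $1/C$ of them.

Identify $\Pi$, in its cyclic order, with $\{0,\dots,k-1\}$, and let
$m=\lceil k^{2/5}\rceil$. Call a triple \emph{admissible} if its elements are all
multiples of $m$, or if they all lie in a cyclic interval with fewer than $m$
elements. The number of admissible triples is at most
$C(k/m)^3+Ckm^2\le Ck^{9/5}$. By Lemma~\ref{lem:triple}, it remains to show that
some admissible triple is separated on each $Q\in\cQ$.

Take a marker in $Q$. On $A$ we have $h_{i,a}=\sum_{v\in\Pi}h_{i,a}(v)H_v$. The
inequality \eqref{eq:marker} is linear, so it is satisfied by $f=H_v$ for some
$v=v_{i,a}\in\Pi$. It follows that, for each $i$, the five vertices $v_{i,a}$ are
distinct and any three of them are separated on $Q$. Since
$H_v(q_{i,a})\le\kappa H_v(x_i)$ by \eqref{eq:harnack}, it also follows that these
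five vertices belong to
\[
I_i=\{v\in\Pi:H_v(x_i)>4H_v(x_j)\text{ for both }j\ne i\}.
\]
By Lemma~\ref{lem:arc}, $I_i$ is an intersection of two cyclic intervals, and
hence a union of at most two.

If each $I_i$ contains a multiple of $m$, then these three multiples are separated
on $Q$, using the vertices $x_1,x_2,x_3$. Otherwise some $I_i$ is a union of at
most two intervals with fewer than $m$ elements each. One of these intervals
contains three of the five vertices $v_{i,a}$, and these form the required triple.
\end{proof}

\subsection{Small cuts}

We use the following version of the planar separator theorem.

\begin{thm}[Djidjev \cite{Djidjev}]\label{thm:separator}
Let the vertices of a finite planar graph have non-negative weights and
non-negative costs $c(v)$. There is a set of vertices of total cost at most
$C_0(\sum_vc(v)^2)^{1/2}$, with $C_0$ universal, whose removal leaves no component
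with more than $2/3$ of the total weight.
\end{thm}

We take the weight of $v$ to be $c(v)^2$ and iterate, as in \cite{LT}, splitting
every component whose weight exceeds a given $m$. Let $w$ be the total weight. The
pieces with weight in $((3/2)^jm,(3/2)^{j+1}m]$ are disjoint, so splitting all of
them costs at most $C(2/3)^{j/2}w/\sqrt m$. Summing over $j$ gives the following.
\begin{equation}\label{eq:division}
\begin{gathered}
\text{There is a set of cost at most $Cw/\sqrt m$ whose removal}\\
\text{leaves only components of weight at most $m$.}
\end{gathered}
\end{equation}

\begin{prop}\label{prop:cut}
Assume $(\ast)$. Let $\cS$ be a random family of disjoint finite sets of vertices,
each with a centre, such that $M$ marked by $\cS$ is unimodular. Suppose that
every vertex of each set is joined to its centre by a path of length at most
$r\ge1$ within the set, and that $\tau=\P(\rho\text{ is a centre})>0$. Then with
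positive probability some $S\in\cS$ satisfies $k(S)\le Cr\tau^{-1/2}$.
\end{prop}

\begin{proof}
Let $C_1$ be a large constant, chosen below, and put $\delta=1/(4C_1)$. Take an
increasing sequence of percolations with finite clusters that exhausts $G$,
jointly unimodular with $\cS$ \cite[Lemma~3.2]{AHNR}. Let $K$ be the cluster of
$\rho$ in one of them. Let $n=|K|$, let $t$ be the number of members of $\cS$
contained in $K$, and let $\beta$ be the number of vertices of $K$ with a
neighbour outside $K$. By the mass transport principle, $\E[t/n]\to\tau$ and
$\E[\beta/n]\to0$ along the sequence. Eventually $\E[(t-\beta/\delta)/n]>\tau/2$,
and then with positive probability
\[
t\ge\tau n/2\qquad\text{and}\qquad\beta\le\delta t.
\]
We work on this event.

In the subgraph induced by $K$, contract each of the $t$ sets to a vertex. Give
the contracted vertices cost $\sqrt{n/t}$ and all other vertices cost $1$, so that
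the total weight is at most $2n$. Applying \eqref{eq:division} with $m=C_1n/t$
gives a set $\Sigma$ of cost at most $C\sqrt{nt/C_1}$. For $C_1$ large, $\Sigma$
contains at most $t/2$ contracted vertices, and $|\Sigma|\le\sqrt{nt}$.

Each component of the complement of $\Sigma$ contains at most $C_1$ contracted
vertices, so at least $t/(2C_1)$ components contain one. At most $\beta$ of these
are adjacent in $G$ to $V\setminus K$. We call the rest \emph{good}, and their
number $t'$ is at least $t/(4C_1)$. The adjacency graph between the good
components and $\Sigma$ is bipartite and planar, so it has at most
$2(t'+|\Sigma|)$ edges. Hence some good component has at most $C\tau^{-1/2}$
neighbours in $\Sigma$. Let $S$ be a member of $\cS$ in this component.

Let $O$ be the infinite component of $G\setminus(K\cup\partial K)$; its complement
is finite. By Menger's theorem there are $k(S)$ paths from $S$ to $O$ with
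disjoint interiors. Each of them meets one of the neighbours just counted, which
is either a single vertex or a set $S'\in\cS$. A single vertex lies on at most one
of the paths.

To bound the number of paths that meet $S'$, contract $S$ to a point, and likewise
a finite connected subset of $O$ containing the other endpoints. The paths are now
internally disjoint arcs between two points of the plane, so they are cyclically
ordered. A path in $S'$ that joins two of them must meet all the paths on one of
the two sides between them. Any two vertices of $S'$ are joined by a path in $S'$
of length at most $2r$, so $S'$ meets at most $4r+1$ of the paths. Thus
$k(S)\le C(4r+1)\tau^{-1/2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:degrees}}

Fix $j\ge1$ and put $r=(j+1)^2$. Let $G_j$ be the subgraph induced by the vertices
of degree less than $2^{j+1}$, and call a vertex of $G_j$ a \emph{hub} if its
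degree in $G$ is at least $2^j$. Give the hubs independent uniform labels. Assign
each vertex within $G_j$-distance $r$ of a hub to the nearest hub, breaking ties
by the smallest label. The resulting \emph{cells} are disjoint, and each contains
the $G_j$-geodesics from its vertices to its hub. So Proposition~\ref{prop:count}
applies to each cell with $\lambda\le Cj^3$.

Let $\tau_m$ be the probability that $\rho$ is a hub whose cell contains at least
$m$ marked vertices. Markov's inequality gives $\tau_m\le C2^{-j}$. If
$\tau_m>0$, we apply Proposition~\ref{prop:cut} to the family of such cells, and
then Proposition~\ref{prop:count} to the cell that it provides. This gives
\[
m\le Cj^9\big(j^2\tau_m^{-1/2}\big)^{9/5}\le Cj^{13}\tau_m^{-9/10}.
\]
Let $E_j$ be the event that $\rho$ is marked and lies in a cell. By the mass
transport principle,
\[
\P(E_j)=\sum_{m\ge1}\tau_m
\le C\sum_{m\ge1}\min\Big\{2^{-j},\,(j^{13}/m)^{10/9}\Big\}
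\le Cj^{13}2^{-j/10}.
\]
So almost surely only finitely many of the events $E_j$ occur.

Suppose that $\rho$ is marked and that $\deg(v)>2^{\sqrt{d(\rho,v)}}$ for some
$v\neq\rho$. Choose $j$ so that the largest degree on a geodesic from $\rho$ to
$v$ lies in $[2^j,2^{j+1})$. Then $d(\rho,v)<(j+1)^2$, and $E_j$ occurs. Hence, on
the event that $\rho$ is marked, there are almost surely only finitely many such
$v$. The conclusion of the proposition thus has positive probability. It does not
depend on the root, so it holds almost surely. \qed

\section{Positive Harmonic Functions}\label{sec:positive}

\begin{thm}[Theorem~\ref{thm:main}, \eqref{iPar} implies \eqref{iPos}]
\label{thm:positive}
Let $(M,\rho)$ be as in Theorem~\ref{thm:main}. If $M$ is parabolic, then almost
surely every positive harmonic function on $M$ is constant.
\end{thm}

If the conclusion fails then $(\ast)$ holds by ergodicity, and we assume $(\ast)$
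throughout the section.

\subsection{The frontier of the trace}

Let $\Gamma$ be the subgraph formed by the edges that $X$ traverses, and let $R$
be its vertex set. Since $\Gamma$ is infinite, connected and properly embedded in
the plane, each unbounded face $\Phi$ of $\Gamma$ is a topological half-plane whose
boundary is traced by a bi-infinite walk in $\Gamma$; see
\cite[\S\S2.1, 4.1]{AHNR}. We number the \textbf{corners} of this walk
consecutively by $\Z$. The vertices at corners $c$ and $c'$ are within distance
$|c-c'|$ of each other. Each edge joining $R$ to a vertex inside $\Phi$ starts in
one of these corners, and these edges are linearly ordered along the boundary of
$\Phi$.

\begin{lem}\label{lem:crosscut}
Let $e<e'<e''$ be three such edges, with endpoints $a,a',a''$ inside $\Phi$. Let
$\gamma$ be a path in $G\setminus R$ from $a$ to $a''$. Then every ray in
$G\setminus R$ from $a'$ meets $\gamma$.
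\end{lem}

\begin{proof}
We may assume that $\gamma$ is simple. Together with $e$ and $e''$ it forms a
crosscut of the half-plane $\Phi$. The bounded part that is cut off contains the
interior of $e'$ and only finitely many vertices. A ray from $a'$ that avoids $R$
can leave this part only through $\gamma$.
\end{proof}

\begin{lem}\label{lem:corners}
Suppose that a set of corners of $\Gamma$ is selected by a measurable rule that
does not refer to the origin of time. Almost surely, in every unbounded face, the
selected set is either empty or has positive density in both directions.
\end{lem}

\begin{proof}
Corners correspond to oriented edges of $\Gamma$. Since $X$ is transient, we can
date each corner by the first time at which $X$ traverses its edge. At most two
corners have any given date. So $\P_\rev$ induces a finite measure on triples
consisting of $M$, $X$ and a corner of date $0$. Consider the transformation that
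moves to the next corner of the same face, and then shifts time so that this
corner has date $0$. It is invertible, and it acts on each of countably many
pieces by a fixed time shift, so it preserves the measure. By Birkhoff's theorem
for this transformation and its inverse, almost every selected corner sees a
positive density of selected corners in both directions.
\end{proof}

\begin{lem}\label{lem:order}
Almost surely, each unbounded face of $\Gamma$ contains at most one infinite
component $U$ of $G\setminus R$, and the edges from $R$ to such a component are
ordered like $\Z$.
\end{lem}

\begin{proof}
Since $G$ is one-ended and $R$ is infinite, infinitely many edges join $R$ to $U$.
By Lemma~\ref{lem:crosscut}, no edge to another infinite component lies between
two of them. So a face contains at most two infinite components. Select each
corner that contains the first or the last edge to an infinite component. Finitely
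many corners are selected in each face, so by Lemma~\ref{lem:corners} none are.
Both claims follow.
\end{proof}

For such a component $U$ we write these edges as $e_i$, $i\in\Z$, with endpoints
$a_i\in U$ and $b_i\in R$.

\subsection{Martin limits}

Let $\cK(U)$ be the set of positive multiples of pointwise limits
\[
\lim_{n\to\infty}\frac{g_U(y_n,\cdot)}{g_U(y_n,a_0)},\qquad y_n\to\infty\text{ in }U.
\]
These functions are positive and harmonic on $U$ and vanish outside it. For
$u\in\cK(U)$ we put
\[
\tilde u(i)=u(a_i)/\deg(b_i).
\]

\begin{lem}\label{lem:unimodal}
Let $y\in U$ and $u\in\cK(U)$, and put $\phi(i)=g_U(y,a_i)/u(a_i)$. Then
\begin{equation}\label{eq:unimodal}
\phi(j)\ge\min\{\phi(i),\phi(k)\}\qquad\text{whenever }i<j<k.
\end{equation}
Consequently $\tilde u/\tilde u'$ is monotone for all $u,u'\in\cK(U)$.
\end{lem}

\begin{proof}
Suppose that $\phi(j)<t<\min\{\phi(i),\phi(k)\}$, and let $F=g_U(y,\cdot)-tu$. By
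Lemma~\ref{lem:connected} there is a path from $a_i$ to $a_k$ on which $F>0$. The
function $F$ is superharmonic on $U$ and vanishes outside it. So the component of
$\{F<0\}$ containing $a_j$ is infinite, and contains a ray from $a_j$. This
contradicts Lemma~\ref{lem:crosscut}.

Passing to the limit, both $\tilde u/\tilde u'$ and its reciprocal satisfy
\eqref{eq:unimodal}. Thus, for $i<j<k$, the value of $\tilde u/\tilde u'$ at $j$
lies between its values at $i$ and $k$, and this sequence is monotone.
\end{proof}

\begin{lem}\label{lem:decay}
Almost surely there are an infinite component $U$ of $G\setminus R$ and a function
$u\in\cK(U)$ such that $\tilde u(i)\to0$ as $|i|\to\infty$.
\end{lem}

\begin{proof}
Let $h$ be as in Lemma~\ref{lem:minimal}. It tends to zero at infinity on $R$ and
is unbounded on $V$. Let $U$ be a component of $G\setminus R$ that contains a
vertex where $h>\max_Rh$. By the maximum principle $U$ is infinite. Let $\sigma$
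be the first time that the walk $Z$ is outside $U$, and define
\[
u(x)=h(x)-\E_x[h(Z_\sigma);\,\sigma<\infty].
\]
This function is non-negative, vanishes outside $U$, and is harmonic on $U$. It is
positive somewhere, and so everywhere, on $U$. By \eqref{eq:harnack} we have
$u(a_i)\le h(a_i)\le\deg(b_i)h(b_i)$, so $\tilde u(i)\to0$.

We claim that $u$ is minimal for the walk killed on leaving $U$. Let $0\le w\le u$
be harmonic on $U$. Then $w$ is subharmonic on $V$ and $w\le h$, so $P^nw$
increases to a harmonic function below $h$. This limit equals $ch$ for some $c$.
For $x\in U$, the strong Markov property gives
\[
P^nw(x)=w(x)+\E_x\big[(P^{n-\sigma}w)(Z_\sigma);\,\sigma\le n\big].
\]
Letting $n\to\infty$ gives $w=cu$, as claimed. Every minimal harmonic function of
an irreducible transient substochastic chain is, up to a constant, a limit of
Martin kernels whose poles tend to infinity \cite[Chapter~7]{Woess}. Hence
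$u\in\cK(U)$.
\end{proof}

The next lemma is the only place where we use Section~\ref{sec:degrees}.

\begin{lem}\label{lem:summable}
Almost surely there are an infinite component $U$, an increasing sequence of
indices $(i_k)_{k\in\Z}$, and functions $u_k\in\cK(U)$ such that
\[
\sum_{i\in\Z}u_k(a_i)<\infty\qquad\text{and}\qquad
\frac{u_k(a_{i_k})}{u_l(a_{i_k})}>\frac{u_k(a_{i_l})}{u_l(a_{i_l})}
\qquad\text{for all }k\ne l.
\]
\end{lem}

\begin{proof}
Call $i$ an \emph{$L$-peak} if there is $u\in\cK(U)$ such that
$\tilde u(j)\le\tilde u(i)$ for all $j$, and $\tilde u(j)\le\tilde u(i)/2$
whenever the corners of $e_i$ and $e_j$ are at least $L$ apart. By
Lemma~\ref{lem:decay} some $U$ has an $L$-peak for some integer $L\ge1$. By
Lemmas~\ref{lem:corners} and~\ref{lem:order}, the corners containing $L$-peaks of
$U$ then have positive density in both directions. We can therefore choose an
increasing sequence of $L$-peaks $(i_k)_{k\in\Z}$ whose corners are at least $L$
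apart, with the corner of $i_k$ having number $O(|k|+1)$. Let $u_k$ be a function
witnessing that $i_k$ is an $L$-peak.

For $k\ne l$, the value of $\tilde u_k/\tilde u_l$ at $i_k$ is at least four times
its value at $i_l$. This is the second assertion. If $k<l$, it follows from
Lemma~\ref{lem:unimodal} that $\tilde u_k/\tilde u_l$ is non-increasing, so that
\[
\frac{\tilde u_k(i)}{\tilde u_k(i_l)}\le\frac{\tilde u_l(i)}{\tilde u_l(i_l)}
\qquad\text{for all }i\ge i_l.
\]
The right side is at most $1$, and is at most $1/2$ when $i=i_{l+1}$. By
induction, $\tilde u_k(i)\le2^{k-l}\tilde u_k(i_k)$ for all $i\ge i_l$. The same
argument applies to the left of $i_k$. Thus, for fixed $k$, the value
$\tilde u_k(i)$ decays exponentially in $|c|$, where $c$ is the corner of $e_i$.

The vertex at corner $c$ is within distance $|c|+O(1)$ of $\rho$. By
Proposition~\ref{prop:degrees} its degree is $e^{o(|c|)}$, and this also bounds the
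number of edges $e_i$ in that corner. Hence
$\sum_iu_k(a_i)=\sum_i\tilde u_k(i)\deg(b_i)$ is finite.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:positive}}

Fix a typical realization of $(M,X)$, and take $U$, $(i_k)$ and $(u_k)$ as in
Lemma~\ref{lem:summable}. By the intersection property, an independent walk from
any vertex visits $R$ infinitely often almost surely. Choose $y_n\to\infty$ in $U$
such that $g_U(y_n,\cdot)/g_U(y_n,a_0)$ converges to a multiple of $u_0$, and put
\[
\pi_n(i)=g_U(y_n,a_i).
\]
This is the probability that the walk from $y_n$ first leaves $U$ along $e_i$, so
$\pi_n$ is a probability measure on $\Z$.

For large $n$, the ratio $\pi_n(i)/u_1(a_i)$ is strictly larger at $i=i_0$ than at
$i=i_1$. By \eqref{eq:unimodal}, its values for $i>i_1$ are at most its value at
$i_1$. As $\pi_n(i_1)\le1$, we obtain the first of the bounds
\[
\pi_n(i)\le\frac{u_1(a_i)}{u_1(a_{i_1})}\quad(i>i_1),\qquad\qquad
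\pi_n(i)\le\frac{u_{-1}(a_i)}{u_{-1}(a_{i_{-1}})}\quad(i<i_{-1}),
\]
and the second follows in the same way. Both bounds are summable. So the measures
$\pi_n$ are tight, and along a subsequence they converge to a probability measure
$\pi$.

Let $x\in R$. By the strong Markov property and the bound $g(b_i,x)\le g(x,x)$,
\[
g(y_n,x)=\sum_i\pi_n(i)g(b_i,x)\longrightarrow p(x):=\sum_i\pi(i)g(b_i,x)
\]
along this subsequence. By Lemma~\ref{lem:flat}, $p$ is equal to a positive
constant on $R$.

On the other hand, the formula for $p$ defines a finite superharmonic function on
$V$, and $P^np\to0$ pointwise by dominated convergence. Hence $p(Z_n)\to0$ almost
surely along an independent walk $Z$. Since $Z$ visits $R$ infinitely often, this
is a contradiction. \qed

\medskip

Theorems~\ref{thm:speed} and~\ref{thm:positive}, together with the three
implications listed in the introduction, prove Theorem~\ref{thm:main}.

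\section{The Complement of the Trace}

Our example is an asymmetric version of the double canopy tree of
\cite[\S5.2]{AHNR}. Canopy trees with geometrically thickened edges also appear in
\cite{BC,GN}.

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Draw a binary tree of height $n$ in the upper half-plane, with its leaves at
height $0$ on the real line, and add its mirror image in the lower half-plane. In
the upper tree only, replace each edge between heights $j-1$ and $j$ by
$\lceil(3/2)^j\rceil$ parallel edges. As $n\to\infty$ these finite planar maps,
rooted uniformly, converge to a unimodular map made of two canopy trees glued
along their leaves. Its faces are finite, and its expected degree is finite
because $\sum_j(3/4)^j<\infty$. Being a limit of finite planar maps, it is
parabolic by \cite[Theorem~1]{AHNR}.

Fix a leaf $o$, and let $s_k$ be its ancestor $k$ generations back in the lower
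tree. Let $\alpha_k$ be the uniform probability measure on the $2^k$ leaves
descended from $s_k$. Consider the unit flow that starts from $\alpha_k$ and moves
up the upper tree to infinity, split equally among parallel edges. Extend $g$
bilinearly to measures. By Thomson's principle $g(\alpha_k,\alpha_k)$ is at most
the energy of this flow, so the map is transient and
\[
g(\alpha_k,\alpha_k)\le\sum_{j\le k}2^{j-1-k}(2/3)^j+\sum_{j>k}(2/3)^j
\le C(2/3)^k .
\]
The equally split unit flow from $s_k$ to $\alpha_k$ in the lower tree has energy
at most $1$, so $g(s_k,s_k)\le C$.

The graph automorphisms that fix $s_k$ act transitively on the support of
$\alpha_k$. By the Cauchy--Schwarz inequality,
\[
g(o,s_k)=g(\alpha_k,s_k)\le\sqrt{g(\alpha_k,\alpha_k)\,g(s_k,s_k)}
\le C(2/3)^{k/2}.
\]
Each $s_k$ has degree $3$, so the walk from $o$ visits the ray $(s_k)_{k\ge1}$
finitely often almost surely. By irreducibility the same is true from every
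starting point. A tail of this ray therefore lies in the complement of the trace.
\end{proof}

\section{Open Problems}

\subsection{Speed and curvature}

The proof of Theorem~\ref{thm:speed} gives no explicit lower bound.

\begin{question}
Is the speed on a hyperbolic map bounded below by a positive function of the
average curvature and the expected degree?
\end{question}

\subsection{Excluded minors}

Lemma~\ref{lem:triple} uses planarity only through the absence of a $K_{3,3}$
minor, but our other arguments rely on cyclic orders in the plane.

\begin{question}
Let $(G,\rho)$ be an infinite ergodic unimodular random graph of finite expected
degree that excludes a fixed finite graph as a minor. Are invariant amenability,
zero speed, and the constancy of positive harmonic functions equivalent for $G$?
\end{question}

\end{document}
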